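\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\jr}{\langle r\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}

\title[Monopole dynamics]{Monopole dynamics with a massive Higgs field: asymptotic stability and scattering for hedgehog perturbations in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $SU(2)$ Yang--Mills--Higgs equations on $\R^{1+3}$ in the hedgehog ansatz, with a small positive Higgs self-coupling. We prove that the 't Hooft--Polyakov monopole is asymptotically stable: every small perturbation of finite energy converges, in the energy norm, to a pair of free Klein--Gordon waves. No spectral hypothesis and no numerical computation is used. There are two obstacles. The gauge field sees an attractive inverse square potential, which by itself would carry infinitely many bound states, and the two massive fields interact quadratically at long range. Following an idea of Kowalczyk, Martel and Mu\~noz for the $\phi^4$ kink, we correct a virial functional by a term that couples the trapped component to the radiation. We combine it with an inward virial estimate and with a normal form performed on dyadic shells.
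\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
The $SU(2)$ Yang--Mills--Higgs model, with an adjoint Higgs field $\Phi$ and potential $\frac\la4(|\Phi|^2-1)^2$, is the basic field theory containing magnetic monopoles \cite{tH,Pol}. Its flow preserves the \emph{hedgehog ansatz}
\[
A_0=0,\qquad A_i^a=\epsilon_{aik}\frac{x_k}{r^2}\,(1-w(t,r)),\qquad \Phi^a=\frac{x_a}{r}\,h(t,r),\qquad r=|x|,
\]
in which the equations become (see \cite{FV})
\begin{equation}\label{YMH}
\left\{\begin{aligned}
&w_{tt}-w_{rr}+\frac{w(w^2-1)}{r^2}+h^2w=0,\\
&h_{tt}-h_{rr}-\frac2r h_r+\frac{2w^2h}{r^2}+\la(h^2-1)h=0 .
\end{aligned}\right.
\end{equation}
The gauge boson has mass $1$ and the Higgs field has mass $\mu:=\sqrt{2\la}$. The conserved energy is $\int_0^\infty(w_t^2+\frac12r^2h_t^2)\,dr+E_\la(w,h)$, where
\[
E_\la(w,h)=\int_0^\infty\Big(w_r^2+\frac{(w^2-1)^2}{2r^2}+h^2w^2+\frac{r^2h_r^2}{2}+\frac\la4r^2(h^2-1)^2\Big)dr .
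\]
For $\la>0$, the functional $E_\la$ attains its minimum under the conditions $w(0)=1$, $h(\infty)=1$; see \cite{TFS}. Replacing $(w,h)$ by $(\min(|w|,1),\min(|h|,1))$ does not increase $E_\la$. The \emph{'t Hooft--Polyakov monopole} is a minimizer $(W,H)$ with $0\le W,H\le1$. Everything below applies to any such minimizer. An explicit formula is known only in the limit $\la=0$, where one finds the BPS monopole \cite{PS,Bog}
\[
W_0=\frac r{\sinh r},\qquad H_0=\coth r-\frac1r .
\]

Set $w=W+u$, $h=H+\sqrt2\,v/r$ and $U=(u,v)$. Then \eqref{YMH} reads
\begin{equation}\label{eqU}
U_{tt}+\cL U=-N,\qquad \cL=-\partial_r^2+\cV,\qquad \cV=\begin{pmatrix}V_1&c\\ c&V_2\end{pmatrix},
\end{equation}
where
\[
V_1=H^2+\frac{3W^2-1}{r^2},\qquad V_2=\frac{2W^2}{r^2}+\la(3H^2-1),\qquad c=\frac{2\sqrt2\,WH}{r},
\]
and
\begin{equation}\label{defN}
N=\frac Hr\,Q(U)+\frac W{r^2}\binom{3u^2+2v^2}{4uv}+\frac1{r^2}\binom{u^3+2uv^2}{2u^2v+2\la v^3},
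\qquad Q(U)=\sqrt2\binom{2uv}{u^2+3\la v^2}.
\end{equation}
We write $\vec U=(U,U_t)$. The \emph{energy space} is $\cE=H^1_0(0,\infty;\R^2)\times L^2(0,\infty;\R^2)$. Let $\cL_0=-\partial_r^2+\operatorname{diag}(1,\mu^2)$, with the Dirichlet condition at $r=0$. If $U_{tt}+\cL_0U=0$, the components of $U/r$ are free radial Klein--Gordon waves in $\R^3$ with masses $1$ and $\mu$.

\begin{theorem}\label{TH1}
There exists $\la_0>0$ with the following property. For each $\la\in(0,\la_0)$ there is $\ve_0>0$ such that, if $\ve:=\|\vec U(0)\|_{\cE}<\ve_0$, then the solution of \eqref{eqU} is global and $\sup_{t}\|\vec U(t)\|_\cE\lesssim\ve$. Moreover, there exist finite energy solutions $U_\pm$ of $\partial_t^2U_\pm+\cL_0U_\pm=0$ such that
\begin{equation}\label{scat}
\lim_{t\to\pm\infty}\|\vec U(t)-\vec U_\pm(t)\|_\cE=0 .
\end{equation}
In particular, $\|\vec U(t)\|_{H^1(I)\times L^2(I)}\to0$ as $t\to\pm\infty$ for every bounded interval $I\subset(0,\infty)$.
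\end{theorem}

We know of no earlier proof of asymptotic stability of the monopole for any $\la>0$. The theorem also excludes time periodic and quasi-periodic hedgehog excitations near the monopole. It rests on a space-time estimate, in which $\jr:=1+r$.

\begin{theorem}\label{TH2}
In the setting of Theorem \ref{TH1},
\[
\int_\R\int_0^\infty\Big(\frac{|U_r|^2}{\jr^{3/2}}+\frac{|U|^2+|U_t|^2}{\jr^{7/2}}\Big)dr\,dt+\int_\R\int_0^1\frac{|U|^2}{r^3}\,dr\,dt\lesssim\ve^2 .
\]
\end{theorem}

At infinity $V_1=1-r^{-2}+O(e^{-\mu r/2})$, and the coefficient of $r^{-2}$ exceeds the Hardy constant $\frac14$. Hence $-\partial_r^2+V_1$ has infinitely many eigenvalues accumulating at $1$. We show that none of them survives the coupling to the Higgs field.

\begin{theorem}\label{TH3}
For $\la\in(0,\la_0)$, the spectrum of $\cL$ is $[\mu^2,\infty)$ and is purely absolutely continuous.
\end{theorem}

\begin{remark}
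We do not compute $\la_0$. Some restriction on $\la$ is needed in Theorem \ref{TH3}: for $\mu\ge1$, test functions of the form $(u,0)$ show that $\cL$ has infinitely many eigenvalues below its essential spectrum. The constant $\ve_0$ depends on $\la$, and the case $\la=0$ is not considered. We also leave open perturbations outside the hedgehog ansatz. There, true bound states are known to appear already in the BPS limit \cite{BT,RuS}.
\end{remark}

\subsection{Discussion of related results}
The BPS monopole minimizes the energy in its topological class \cite{Bog,CPNS}. Global existence around monopole backgrounds was proved in \cite{BO}, and Stuart \cite{St} justified the geodesic approximation for slowly moving monopoles. These works do not address convergence as $t\to\infty$.

The relaxation of an excited monopole has been studied numerically and formally. For $\la=0$, Fodor and R\'acz \cite{FR} observed a long lived breathing state. Forg\'acs and Volkov \cite{FV} explained it by an infinite sequence of resonances, that is, bound states of the gauge channel which leak into the Higgs channel. Russell and Schroers \cite{RuS} identified the inverse square tail for $\la>0$ and found numerically that the resonances persist. Theorem \ref{TH3} confirms that no eigenvalue remains when $\la$ is small, and Theorem \ref{TH1} shows that the leakage governs the nonlinear dynamics.

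For gauge theory solitons, the closest rigorous result is due to L\"uhrmann, Palacios, Pusateri, Schlag and Shahshahani \cite{LPPSS}. They prove asymptotic stability of the self-dual abelian vortex of degree one under equivariant perturbations in weighted Sobolev spaces, with decay rates. That problem has one internal frequency, and its Fermi golden rule is verified by rigorous numerics. For Klein--Gordon equations with a potential, radiation damping of finitely many modes is treated in \cite{SW,BC,LP}. Scattering of small finite energy solutions to quadratic Klein--Gordon equations without potential is proved in \cite{Sch,GS}.

Our starting point is the work of Kowalczyk, Martel and Mu\~noz \cite{KMM} on the $\phi^4$ kink. They add to a virial functional a term pairing the internal mode with the radiation, and show that the time derivative of the sum is coercive. We use this idea with the whole field $u$ in the role of the internal mode and $v$ in the role of the radiation. A single inequality then replaces infinitely many Fermi golden rule conditions. The other tools we borrow are the Morawetz multiplier \cite{Mor}, Shatah's normal form \cite{Sh}, and Bargmann's bound \cite{Bar}. Regularized virial functionals were used in \cite{KMM2}, and virial estimates were combined with Kato smoothing in \cite{CM}.

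\section{Outline of the proof}

Throughout, $\int=\int_0^\infty dr$ unless indicated otherwise, and $\|\cdot\|$ is the $L^2$ norm in $r$. We fix a smooth nondecreasing function $\chi$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Set
\[
\sigma^2=\int\jr^{-3/2}|U_r|^2+\int_0^1r^{-3}|U|^2,\qquad \ell^2=\int e^{-r/4}|U|^2 .
\]
One integration by parts gives Hardy's inequality
\begin{equation}\label{hardy}
\int\jr^{-7/2}|U|^2\le\frac{16}{25}\int\jr^{-3/2}|U_r|^2\qquad(U\in H^1_0).
\end{equation}
In particular $\ell\lesssim\sigma$. The aim is to bound $\int\sigma^2dt$.

\medskip
1. \emph{Outward and inward virial estimates.} The Morawetz estimate controls $\sigma^2$ up to the term $\int V_1'u^2$, which has the wrong sign because the tail of $V_1$ is attractive. For the same reason, the radial momentum of $u$ outside the core decreases, and this controls the bad term. Measuring the momentum with a finite difference makes the error at the core of lower order. Together, the two estimates reduce the problem to $\int\ell^2dt$.

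\medskip
2. \emph{Coupling of the two fields.} To the dilation virial of $v$ we add a multiple of $\int W(u_tv-uv_t)$. For $\la=0$ the cross terms cancel exactly and the remaining form is positive. This controls $\ell^2$ for small $\la$.

\medskip
3. \emph{Cubic errors.} The term $Q(U)/r$ produces errors $\iint r^{-1}U_rU^2$, whose weight decays too slowly for a direct estimate. Since $0<\mu<2$, the masses $(1,1,\mu)$ and $(\mu,\mu,\mu)$ are nonresonant. A normal form on each shell $r\sim K$ gains a factor $K^{-1}$, and Theorem \ref{TH2} follows.

\medskip
4. \emph{Scattering.} An ODE argument sharpens the weights for linear solutions. Testing \eqref{eqU} against them, and using the normal form again, gives \eqref{scat}.

\medskip
In Section \ref{profile} and Sections \ref{ident}--\ref{linest}, all constants are independent of $\la$. Elsewhere they may depend on $\la$.

\section{Preliminaries}

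\subsection{The monopole for small coupling}\label{profile}

\begin{lemma}\label{le:profile}
For $\la>0$ small, the following holds.

{\rm(i)} The functions $p=(1-W)/r^2$ and $q=H/r$ are smooth radial functions on $\R^5$. As $\la\to0$, they converge in $C^\infty_{\rm loc}(\R^5)$ to $(1-W_0)/r^2$ and $H_0/r$.

{\rm(ii)} For $r\ge1$,
\[
W+|W'|\lesssim e^{-r/2},\qquad 1-H\lesssim r^{-1}e^{-\mu r/2},\qquad -Ce^{-r}\le r^2H'\le Ce^{-\mu r/4}.
\]
\end{lemma}

\begin{proof}
(i) Completing squares gives the Bogomol'nyi identity
\[
E_0(W,H)=1+\int(W'+HW)^2+\frac12\int\Big(rH'-\frac{1-W^2}{r}\Big)^2 .
\]
The test pair $\big(W_0,\,1-(1-H_0)(1-\chi(\mu r))\big)$ shows that $E_\la(W,H)\le1+C\mu$. So both integrals tend to $0$ with $\la$. Also $\|rH'\|\le2$, hence $1-H\le2r^{-1/2}$.

The energy bound and $0\le W,H\le1$ show that $p,q$ are bounded in $H^1_{\rm loc}(\R^5)$. The static equations are
\[
-\Delta p=(2+W)p^2+Wq^2,\qquad -\Delta q=2(1+W)pq+\la(1-H^2)q .
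\]
They hold across the origin, which has zero capacity. The right-hand sides grow at most quadratically, which is subcritical in $\R^5$. They are also polynomial in $x,p,q$. Elliptic regularity therefore gives uniform $C^\infty_{\rm loc}$ bounds.

Any limit as $\la\to0$ satisfies $W'=-HW$, $r^2H'=1-W^2$, $W(0)=1$ and $H(\infty)=1$. Then $(H+1/r)^2-W^2/r^2$ is constant, hence equal to $1$. Thus $y=r/W$ solves $y'=\sqrt{1+y^2}$ with $y(0)=0$, and the limit is $(W_0,H_0)$.

(ii) By (i), we may assume $r\ge R_0$, where $R_0$ is an absolute constant so large that $H\ge\frac34$ and $H^2-r^{-2}\ge\frac14$ there. Then $\frac14W\le W''\le W$, and the maximum principle gives the bound on $W$. The bound on $W'$ follows by interpolation.

Next, $z=r(1-H)=O(r^{1/2})$ solves
\[
-z''+\la H(1+H)z=2W^2H/r=O(e^{-r}),\qquad \la H(1+H)\ge\mu^2/4 .
\]
For $\mu\le\frac12$, a fixed multiple of $2e^{-\mu r/2}-e^{-r/2}$ is a supersolution. Hence $z\lesssim e^{-\mu r/2}$.

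Finally, $(r^2H')'=2W^2H-\la rH(1+H)z$ is integrable, and the limit of $r^2H'$ must vanish since $1-H$ decays exponentially. Integrating from infinity,
\[
-Ce^{-r}\le r^2H'\le C\mu^2\int_r^\infty se^{-\mu s/2}ds\lesssim e^{-\mu r/4}.\qedhere
\]
\end{proof}

We record the consequences for $\cV$. The matrix $\cV-2r^{-2}I$ is a polynomial in $r^2,p,q,\la$. Therefore
\begin{equation}\label{V0}
\cV-2r^{-2}I\ \text{ is bounded, and converges in $C^1_{\rm loc}([0,\infty))$ as $\la\to0$.}
\end{equation}
For $r\ge1$, using $\mu^2r^{-2}e^{-\mu r/4}\lesssim\mu^{1/2}r^{-7/2}$, we have
\begin{gather}
|c|+|c'|\lesssim e^{-r/2},\qquad |V_2|\lesssim e^{-r}+\la,\qquad |V_2'|\lesssim e^{-r}+\mu^{1/2}r^{-7/2},\label{V1}\\
|V_1-1+r^{-2}|+|V_2-\mu^2|+|c|\lesssim e^{-\mu r/2}.\label{V2}
\end{gather}
Since $V_1'=2HH'+2r^{-3}+O(e^{-r})$, there is $R\ge2$, independent of $\la$, such that
\begin{equation}\label{V3}
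r^{-3}\le V_1'(r)\lesssim r^{-2}\qquad\text{for }r\ge R .
\end{equation}

\subsection{The Cauchy problem}\label{cauchy}
The map $U\mapsto\tilde U=r^{-2}U$ identifies $L^2$, $H^1_0$ and $H^2_0$ on $(0,\infty)$ with the radial subspaces of $L^2$, $H^1$ and $H^2$ on $\R^5$, by the Hardy and Rellich inequalities. It turns $-\partial_r^2+2r^{-2}$ into $-\Delta$. By \eqref{V0} and \eqref{V2}, $\cL$ is thus self-adjoint on $H^2_0$, with essential spectrum $[\mu^2,\infty)$. We call $U$ \emph{regular} if $U\in C(H^2_0)\cap C^1(H^1_0)\cap C^2(L^2)$.

On bounded subsets of $H^1_0\subset L^\infty$,
\[
\|N(U)-N(U^*)\|\lesssim\|U-U^*\|+\big(\|\tilde U\|_{L^4(\R^5)}+\|\tilde U^*\|_{L^4(\R^5)}\big)\|\tilde U-\tilde U^*\|_{L^4(\R^5)} .
\]
The energy norm and the $L^1_tL^2_x$ norm of the source control the $L^4_{t,x}$ norm for the wave equation on $\R^{1+5}$ (see \cite{KT}). The usual contraction argument then shows that \eqref{eqU} is locally well posed in $\cE$, with $N\in L^1_{\rm loc}L^2$ and a time of existence depending only on $\|\vec U(0)\|_\cE$. The flow is continuous, and data in $H^2_0\times H^1_0$ give regular solutions. The conserved energy, minus that of the monopole, equals
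\begin{equation}\label{energy}
\|U_t\|^2+\langle\cL U,U\rangle+O\big(\|U\|_{H^1}^3+\|U\|_{H^1}^4\big).
\end{equation}

\section{Virial type arguments}

In Sections \ref{ident}--\ref{linest}, $U$ is any regular function on $[0,T]$, and $N=(N_1,N_2)$ simply denotes $-(U_{tt}+\cL U)$.

\subsection{Virial type identities}\label{ident}
Let $\delta\in(0,1)$ and $A\ge1$ be parameters to be fixed. Put
\[
b=2-\jr^{-1/2},\qquad \rho=\chi(\cdot/R),\qquad Df(r)=\frac{f(r+\delta)-f(r-\delta)}{2\delta}.
\]
Let $a$ be smooth, with $a(r)=r$ on $[0,A]$, $0\le a'\le1$, and $a'=0$ on $[2A,\infty)$. Define
\[
M_1U=bU_r+\tfrac12b'U,\qquad M_2U=\binom{\rho D(\rho u)}{0},\qquad M_3U=\binom{-\sqrt2\,Wv}{av_r+\sqrt2\,Wu},
\]
and
\[
\cI_j=\int U_t\cdot M_jU,\qquad \cN_j=\int_0^T\!\!\int N\cdot M_jU\,dt .
\]
The identities below hold by density of $C_c^\infty(0,\infty)$ in $H^2_0$, so there are no boundary terms.

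First, integration by parts gives
\begin{equation}\label{I1}
-\dot\cI_1=\int b'|U_r|^2-\frac14\int b'''|U|^2-\frac12\int b\,\cV'U\cdot U+\int N\cdot M_1U .
\end{equation}

Second, $y=\rho u$, extended by zero to $\R$, solves
\[
y_{tt}-y_{rr}+V_1y=g-\rho N_1,\qquad g=-\rho cv-2\rho'u_r-\rho''u .
\]
The operator $D$ is antisymmetric and commutes with $\partial_r^2$. Moreover,
\[
-\int V_1\,y\,Dy=\frac1{2\delta}\int\big(V_1(r+\delta)-V_1(r)\big)y(r)y(r+\delta)\,dr .
\]
Hence
\begin{equation}\label{I2}
\dot\cI_2=\frac1{2\delta}\int_R^\infty V_1'(s)\int_{s-\delta}^sy(r)y(r+\delta)\,dr\,ds+\int g\,Dy-\int N\cdot M_2U .
\end{equation}

Third, the equation for $W$ gives $W''-(V_1-V_2)W=\la(3H^2-1)W$. Therefore
\begin{align*}
\frac d{dt}\int W(u_tv-uv_t)&=\int\Big(2W'uv_r+\la(3H^2-1)Wuv+Wc(u^2-v^2)+W(N_2u-N_1v)\Big),\\
\frac d{dt}\int av_rv_t&=\int\Big(-\frac{a'}2(v_t^2+v_r^2)+\frac{(aV_2)'}2v^2-acuv_r-av_rN_2\Big).
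\end{align*}
Since $\cI_3=\int av_rv_t-\sqrt2\int W(u_tv-uv_t)$, we obtain
\begin{equation}\label{I3}
-2\dot\cI_3=\int a'v_t^2+\int\cD+2\int N\cdot M_3U,
\end{equation}
where, with $P=8W^2H/r$,
\[
\cD=a'v_r^2+Pu^2-\big((aV_2)'+P\big)v^2+4\sqrt2\Big(W'+\frac arWH\Big)uv_r+2\sqrt2\,\la(3H^2-1)Wuv .
\]

\subsection{Coercivity of the form $\cD$}

\begin{lemma}\label{le:coer}
For every $\eta>0$ there exist $A$, $C_\eta$ and $\la_\eta>0$ such that, for $0<\la<\la_\eta$ and $U\in H^2_0$,
\[
\ell^2\le C_\eta\int\cD+\eta\,\sigma^2 .
\]
\end{lemma}

\begin{proof}
{\bf Step 1.} For $\la=0$ and $r\le A$, both cross terms vanish because $W_0'=-H_0W_0$. We find $\cD=v_r^2-Zv^2+P_0u^2$, where
\[
P_0=\frac{8(r\coth r-1)}{\sinh^2r},\qquad Z=\Big(\frac{2r}{\sinh^2r}\Big)'+P_0=\frac{4r\coth r-6}{\sinh^2r}.
\]
The function $P_0$ is continuous and positive on $[0,\infty)$. The function $Z$ is positive exactly for $r>r_*$, where $r_*\coth r_*=\frac32$. Since $r\coth r<1+r^2/3$, we have $r_*^2>\frac32$. Now
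\[
rZ=-2\Big(\frac{r^2}{\sinh^2r}\Big)'-\frac{2r}{\sinh^2r},\qquad \frac{r_*^2}{\sinh^2r_*}=\frac94-r_*^2,\qquad\int_{r_*}^\infty\frac{r\,dr}{\sinh^2r}\ge\frac32-r_* .
\]
Consequently
\[
\int_{r_*}^\infty rZ\,dr\le\frac32+2r_*-2r_*^2\le\sqrt6-\frac32<\frac{19}{20}.
\]
As $v(r)^2\le r\int_0^Av_r^2$ for $r\le A$, this yields $\int_0^A(v_r^2-Zv^2)\ge\frac1{20}\int_0^Av_r^2$.

\medskip
{\bf Step 2.} Let $o(1)$ denote a quantity that tends to $0$ with $\la$ when $A$ is fixed. By Lemma \ref{le:profile}(i) and \eqref{V0}, the coefficients of $\cD$ differ from those of Step 1 by $o(1)$, uniformly on $(0,A]$.

For $r\ge A$ we discard $a'v_r^2+Pu^2\ge0$. The coefficients of the cross terms are $O(e^{-r/2})$. By \eqref{V1},
\[
|(aV_2)'|+P\lesssim re^{-r}+\la\mathbf 1_{r\le2A}+A\mu^{1/2}r^{-7/2}.
\]
Using \eqref{hardy}, we conclude that
\[
\int\cD\ge\int_0^A\Big(\frac1{20}v_r^2+P_0u^2\Big)-\big(Ce^{-A/4}+o(1)\big)\sigma^2 .
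\]
For $1\le B\le A$, we also have
\[
\ell^2\le C_B\int_0^B\Big(\frac1{20}v_r^2+P_0u^2\Big)+Ce^{-B/8}\sigma^2 .
\]
It suffices to choose $B$ large, then $A$ large, then $\la$ small.
\end{proof}

\subsection{The linear estimate}\label{linest}

\begin{proposition}\label{pr:lin}
There exist $\delta$, $A$ and $\la_0>0$ such that the following holds for $0<\la<\la_0$. If $U$ is regular and $\sup_{[0,T]}\|\vec U\|_\cE\le\ve$, then
\[
\int_0^T\sigma^2dt\lesssim\ve^2+|\cN_1|+|\cN_2|+|\cN_3| ,
\]
with a constant independent of $T$.
\end{proposition}

\begin{proof}
Let $k=1$ on $(0,R)$ and $k=V_1'$ on $[R,\infty)$. Set
\[
\Sigma^2=\int_0^T\sigma^2dt,\qquad \Gamma^2=\int_0^T\ell^2dt,\qquad X^2=\int_0^T\!\!\int ku^2\,dt .
\]
Note that $|\cI_1|+|\cI_2|\lesssim\ve^2$ uniformly in $\delta$, and $|\cI_3|\lesssim A\ve^2$.

\medskip
{\bf Step 1.} We have $b'=\frac12\jr^{-3/2}$ and $b'''=\frac{15}8\jr^{-7/2}$. By \eqref{hardy}, the first two terms in \eqref{I1} add up to at least $\frac15\int\jr^{-3/2}|U_r|^2$. Since $1\le b\le2$, \eqref{V0} and \eqref{V1} give
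\[
-\frac b2\,\cV'U\cdot U\ge\frac{2|U|^2}{r^3}\mathbf 1_{r\le1}-C\big(ku^2+e^{-r/2}|U|^2+\mu^{1/2}\jr^{-7/2}v^2\big).
\]
For small $\mu$, the last term is absorbed by \eqref{hardy}. Integrating \eqref{I1},
\begin{equation}\label{out}
\Sigma^2\lesssim\ve^2+X^2+\Gamma^2+|\cN_1| .
\end{equation}

{\bf Step 2.} In \eqref{I2}, both $y(r)$ and $y(r+\delta)$ differ from $y(s)$ by at most $\int_{s-\delta}^{s+\delta}|y_r|$. Thus
\[
y(r)y(r+\delta)\ge\frac12y(s)^2-6\delta\int_{s-\delta}^{s+\delta}y_r^2 .
\]
By \eqref{V3}, the first term in \eqref{I2} is at least $\frac14\int ky^2-C\delta^2\sigma^2$. Next, \eqref{V1} gives $\|e^{r/8}g\|\lesssim\sigma$, while $\|e^{-r/8}Dy\|\lesssim\delta^{-1}\ell$. Finally, $\int ku^2\le\int ky^2+C\ell^2$ and $\ell\lesssim\sigma$. Hence
\begin{equation}\label{in}
X^2\lesssim\ve^2+\delta^2\Sigma^2+\delta^{-1}\Sigma\Gamma+|\cN_2| .
\end{equation}

{\bf Step 3.} Insert \eqref{in} into \eqref{out}, use $\delta^{-1}\Sigma\Gamma\le\delta^2\Sigma^2+\delta^{-4}\Gamma^2$, and fix $\delta$ small. We get
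\[
\Sigma^2\le C_*\big(\ve^2+\Gamma^2+|\cN_1|+|\cN_2|\big),
\]
with $C_*$ independent of $\la$ and $A$. Apply Lemma \ref{le:coer} with $\eta=1/(2C_*)$; this fixes $A$ and $\la_0$. Together with \eqref{I3}, it gives $\Gamma^2\le\eta\Sigma^2+C(\ve^2+|\cN_3|)$, and the proposition follows.
\end{proof}

\subsection{Spectrum and orbital stability}
From now on $\la\in(0,\la_0)$ is fixed. Time derivatives will be estimated by means of the identity
\begin{equation}\label{equi}
\frac d{dt}\int\varpi\,U\cdot U_t=\int\varpi\big(|U_t|^2-|U_r|^2-\cV U\cdot U-N\cdot U\big)+\frac12\int\varpi''|U|^2 ,
\end{equation}
valid for smooth weights $\varpi$ that are bounded together with their derivatives.

\begin{proposition}\label{pr:orb}
We have $\langle\cL U,U\rangle\gtrsim\|U\|_{H^1}^2$ on $H^1_0$. If $\ve=\|\vec U(0)\|_\cE$ is small, the solution of \eqref{eqU} is global and $\sup_t\|\vec U(t)\|_\cE\lesssim\ve$.
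\end{proposition}

\begin{proof}
Since $(W,H)$ is a minimizer, $\cL\ge0$. If $\cL Y=0$ with $Y\in H^2_0$, Proposition \ref{pr:lin} applied to $U(t)=Y$ gives $T\sigma^2\lesssim\|Y\|_{H^1}^2$ for all $T$. So $Y=0$. The essential spectrum starts at $\mu^2>0$, hence $\langle\cL U,U\rangle\gtrsim\|U\|^2$. By \eqref{V0}, also $\langle\cL U,U\rangle\ge\|U_r\|^2-C\|U\|^2$. This proves coercivity. The second statement follows from \eqref{energy} by continuity in time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TH3}]
Let $\Psi$ be a regular solution of $\Psi_{tt}+\cL\Psi=0$. Its energy is conserved and coercive. Proposition \ref{pr:lin}, and \eqref{equi} with $\varpi=\jr^{-7/2}$, give
\begin{equation}\label{linLED}
\int_\R\!\int\Big(\frac{|\Psi_r|^2}{\jr^{3/2}}+\frac{|\Psi|^2+|\Psi_t|^2}{\jr^{7/2}}\Big)dt\lesssim\|\vec\Psi(0)\|_\cE^2 .
\end{equation}
We have $\Psi_t=\operatorname{Im}(e^{-it\sqrt\cL}f)$ with $f=\sqrt\cL\Psi(0)+i\Psi_t(0)$. Applying \eqref{linLED} for $f$ and for $if$, and using density, we get
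\[
\int_\R\|\jr^{-7/4}e^{-it\sqrt\cL}f\|^2dt\lesssim\|f\|^2\qquad\text{for all }f\in L^2 .
\]
By Kato's theorem \cite[Theorem XIII.23]{RS}, such an estimate implies that the range of $\jr^{-7/4}$ lies in the absolutely continuous subspace. This range is dense.
\end{proof}

\section{End of the proof of Theorem \ref{TH1}}

\subsection{A normal form}
In this subsection, functions are defined on $\R$. Let $m_1,m_2,m_3>0$, each smaller than the sum of the other two, and let $\Lambda_j=(m_j^2-\partial_r^2)^{1/2}$. Consider real functions $y_j\in C(H^1)\cap C^1(L^2)$ such that $g_j:=(\partial_t^2+\Lambda_j^2)y_j\in C(L^2)$. Set
\[
z_j^\pm=y_j\pm i\Lambda_j^{-1}\partial_ty_j,\qquad [h]=\|h\|^{1/2}\|h'\|^{1/2}.
\]
We omit the signs when they play no role.

\begin{lemma}\label{le:NF}
There are eight trilinear forms $B$ satisfying
\begin{align}
|B(h_1,h_2,h_3)|&\lesssim\|h_i\|_{H^1}\|h_j\|\,[h_k]\qquad\text{whenever }\{i,j,k\}=\{1,2,3\},\label{B1}\\
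|B(h_1',h_2,h_3)|&\lesssim\|h_1\|_{H^1}\big(\|h_2'\|\,[h_3]+[h_2]\,\|h_3'\|\big),\label{B2}
\end{align}
such that $\int_{T_1}^{T_2}\int_\R y_1y_2y_3\,dr\,dt$ is a linear combination, with fixed coefficients, of the values of $B(z_1,z_2,z_3)$ at $T_1$ and $T_2$, and of the integrals over $[T_1,T_2]$ of
\[
B(\Lambda_1^{-1}g_1,z_2,z_3),\qquad B(z_1,\Lambda_2^{-1}g_2,z_3),\qquad B(z_1,z_2,\Lambda_3^{-1}g_3).
\]
\end{lemma}

\begin{proof}
For $\xi_1+\xi_2+\xi_3=0$ and $\iota\in\{\pm\}^3$, let $\omega_j=(m_j^2+\xi_j^2)^{1/2}$ and $\phi_\iota=\sum_j\iota_j\omega_j$. We first check the classical bound
\begin{equation}\label{phase}
|\phi_\iota|^{-1}\lesssim\min(\omega_1,\omega_2,\omega_3).
\end{equation}
This is clear if the signs agree. Otherwise we may assume $\phi_\iota=\omega_1+\omega_2-\omega_3$ and $\omega_1\ge\omega_2$. Write $\xi_j=m_j\sinh\theta_j$. Since $m_3<m_1+m_2$,
\[
(\omega_1+\omega_2)^2-\omega_3^2=m_1^2+m_2^2-m_3^2+2m_1m_2\cosh(\theta_1-\theta_2)\gtrsim\cosh(\theta_1-\theta_2)\gtrsim\frac{\omega_1}{\omega_2}.
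\]
In particular $\omega_1+\omega_2+\omega_3\le4\omega_1$, and so $\phi_\iota\gtrsim1/\omega_2$. If $\omega_3\le\omega_2$, then $\phi_\iota\ge\omega_1\gtrsim1$. This proves \eqref{phase}.

Define
\[
B_\iota(h_1,h_2,h_3)=\frac1{(2\pi)^2}\iint\phi_\iota^{-1}\,\hat h_1(\xi_1)\hat h_2(\xi_2)\hat h_3(-\xi_1-\xi_2)\,d\xi_1d\xi_2 .
\]
Then \eqref{B1} follows from \eqref{phase}, Young's inequality and $\|\hat h\|_{L^1}\lesssim[h]$. Estimate \eqref{B2} follows from \eqref{B1} and $\xi_1=-\xi_2-\xi_3$.

Since $i\partial_tz_j^\pm=\pm\Lambda_jz_j^\pm\mp\Lambda_j^{-1}g_j$, the function $i\frac d{dt}B_\iota(z_1^{\iota_1},z_2^{\iota_2},z_3^{\iota_3})$ equals $\int z_1^{\iota_1}z_2^{\iota_2}z_3^{\iota_3}$ plus a signed sum of the three terms in the statement. This computation is justified by mollifying in $r$. We sum over $\iota$, use $2y_j=z_j^++z_j^-$, and integrate in time.
\end{proof}

\subsection{Control of the error terms. Proof of Theorem \ref{TH2}}
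Let $U$ be a solution as in Proposition \ref{pr:orb}. Assign the mass $1$ to $u$ and the mass $\mu$ to $v$. Fix a smooth dyadic partition $\sum_{K\in2^{\mathbb Z}}\zeta(r/K)=1$ with $\operatorname{supp}\zeta\subset[\frac12,2]$. Fix also a smooth $\tilde\zeta$, supported in $[\frac14,4]$ and equal to $1$ on $[\frac12,2]$. For $K\ge8$, let
\[
I_K=[K/8,8K],\qquad n(t)=\|U_r\|_{L^2(I_K)}+K^{-1}\|U\|_{L^2(I_K)} .
\]

\begin{lemma}\label{le:shell}
Let $f\in\{u,v\}$ and $|\theta|\le1$. Let $\varphi$ be smooth and supported in $[K/4,4K]$, with $|\varphi^{(j)}|\lesssim K^{-j}$ for $j\le2$. Define $g$ and $z$ as above from $y(t,r)=\varphi(r)f(t,r+\theta)$ and the mass of $f$. Then
\[
\|z\|_{H^1}\lesssim\ve,\qquad\|g\|\lesssim K^{-1}(\ve n)^{1/2},\qquad\int_{T_1}^{T_2}\big(n^2+\|z_r\|^2\big)dt\lesssim\ve^2+K^{3/2}\int_{T_1}^{T_2}\sigma^2dt .
\]
\end{lemma}

\begin{proof}
The first bound is immediate, and $n^2\lesssim K^{3/2}\sigma^2$ by \eqref{hardy}. If $m$ is the mass of $f$, then \eqref{defN} and \eqref{V2} give $|f_{tt}-f_{rr}+m^2f|\lesssim r^{-2}|U|+r^{-1}|U|^2$ for $r\ge1$. Hence
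\[
\|g\|\lesssim K^{-1}n+K^{-1}\|U\|_{L^\infty(I_K)}\|U\|_{L^2(I_K)} .
\]
We have $n\lesssim\ve$ and $\|U\|_{L^\infty(I_K)}^2\lesssim\ve n$. This gives the stated bound on $g$, and also $\|g\|\lesssim n$.

Let $S=\partial_r\Lambda^{-1}$, which is bounded on $L^2$. Then $\|z_r\|^2=\|y_r\|^2+\|Sy_t\|^2$ and
\[
\frac d{dt}\langle Sy,Sy_t\rangle=\|Sy_t\|^2-\|y_r\|^2+\langle Sy,Sg\rangle .
\]
Since $\|Sy\|\lesssim\|y_r\|\lesssim n$ and $|\langle Sy,Sy_t\rangle|\lesssim\ve^2$, integration in time completes the proof.
\end{proof}

For the rest of this subsection $U$ is regular, and $\Sigma^2=\int_0^T\sigma^2dt<\infty$.

\begin{lemma}\label{le:tri}
Let $(f_1,f_2,f_3)$ be $(v,v,v)$ or a permutation of $(u,u,v)$, extended by zero to $r<0$. Let $|\theta|\le1$, and let $\omega$ be smooth with $|\omega^{(j)}|\lesssim\jr^{-1-j}$ for $j\le2$. Then
\[
\Big|\int_0^T\!\!\int\omega(r)\,\partial_rf_1(t,r+\theta)\,f_2(t,r)f_3(t,r)\,dr\,dt\Big|\lesssim\ve(\ve^2+\Sigma^2).
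\]
\end{lemma}

\begin{proof}
Insert the partition of unity. The terms with $K<8$ together contribute $O(\ve\Sigma^2)$. For $K\ge8$, the contribution is $K^{-1}\iint(\partial_ry_1)y_2y_3$, where
\[
y_1=\tilde\zeta(r/K)f_1(\cdot+\theta),\qquad y_2=K\omega\,\zeta(r/K)f_2,\qquad y_3=\tilde\zeta(r/K)f_3 .
\]
Since $0<\mu<2$, Lemma \ref{le:NF} applies to $(\partial_ry_1,y_2,y_3)$. Let $d=\sum_j\|\partial_rz_j\|$, so that $[z_j]\lesssim(\ve d)^{1/2}$.

By \eqref{B2}, the boundary terms are $O(\ve^3)$. For the term containing $g_1$ we use \eqref{B2}. For those containing $g_2$ or $g_3$ we use \eqref{B1}, with the $H^1$ norm on $\Lambda_j^{-1}g_j$ and the $L^2$ norm on $\partial_rz_1$. By Lemma \ref{le:shell}, each of these terms is bounded by a constant times
\[
\|g_j\|\,\ve^{1/2}d^{3/2}\lesssim K^{-1}\ve\,n^{1/2}d^{3/2}\lesssim K^{-1}\ve\,(n^2+d^2).
\]
The shell therefore contributes $O\big(K^{-1}\ve^3+K^{-1/2}\ve\Sigma^2\big)$, which is summable over dyadic $K$.
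\end{proof}

\begin{proof}[Proof of Theorem \ref{TH2}]
Write $N=r^{-1}\chi\,Q(U)+N^\flat$. By \eqref{defN} and Lemma \ref{le:profile},
\[
|N^\flat|\lesssim r^{-2}\big(e^{-\mu r/2}|U|^2+|U|^3\big).
\]
We have $|U|\lesssim\ve\min(1,r^{1/2})$ and
\[
\jr^{-3/4}|U(r)|^2\le2\int_0^r\langle s\rangle^{-3/4}|U||U_r|\,ds\lesssim\ve\sigma .
\]
Treating $r\le1$ and $r\ge1$ separately, we obtain
\begin{equation}\label{Nflat}
\|\jr^{5/4}N^\flat\|\lesssim\ve\sigma .
\end{equation}
Since $\|\jr^{-3/4}M_jU\|\lesssim\sigma$, the contribution of $N^\flat$ to each $\cN_j$ is $O(\ve\Sigma^2)$. It remains to estimate $\iint r^{-1}\chi\,Q(U)\cdot M_jU$.

For $j=1$, the term $r^{-1}\chi b\,Q(U)\cdot U_r$ is covered by Lemma \ref{le:tri}. For the other term, let $\omega(r)=\int_r^\infty s^{-1}\chi b'\,ds$. Then
\[
\int r^{-1}\chi b'\,Q(U)\cdot U=3\sqrt2\int\omega\,\partial_r(u^2v+\la v^3),
\]
and the lemma applies again.

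For $j=2$, we write
\[
D(\rho u)(r)=\frac1{2\delta}\int_{-\delta}^\delta(\rho u_r+\rho'u)(r+\theta)\,d\theta .
\]
The lemma, with $\omega=r^{-1}\chi(r)\rho(r)\rho(r+\theta)$, handles the part containing $u_r$. The part containing $\rho'$ is compactly supported and contributes $O(\ve\Sigma^2)$.

For $j=3$, the lemma with $\omega=r^{-1}\chi a$ handles the part containing $av_r$. The parts containing $W$ are exponentially localized and contribute $O(\ve\Sigma^2)$.

Proposition \ref{pr:lin} now gives $\Sigma^2\lesssim\ve^2+\ve\Sigma^2$. Hence $\Sigma^2\lesssim\ve^2$ for small $\ve$, uniformly in $T$. Since $|N|\lesssim(1+r^{-2})|U|$, identity \eqref{equi} with $\varpi=\jr^{-7/2}$ gives the bound on $U_t$. Negative times follow by time reversal. For general data in $\cE$, we approximate by regular solutions and use the continuity of the flow and Fatou's lemma.
\end{proof}

\subsection{An improved estimate for the linear flow}

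\begin{lemma}\label{le:sharp}
Let $\Psi=(\Psi_1,\Psi_2)$ be a regular solution of $\Psi_{tt}+\cL\Psi=0$ with $\|\vec\Psi(0)\|_\cE\le1$. For $K\ge1$,
\[
\int_0^\infty\!\!\int_0^K\big(|\Psi|^2+|\Psi_r|^2+|\Psi_t|^2\big)dr\,dt\lesssim K^2 .
\]
\end{lemma}

\begin{proof}
The bound on $\Psi_r$ is contained in \eqref{linLED}. The bound on $\Psi_t$ follows from the other two, by \eqref{equi} with $\varpi=1-\chi(\cdot/K)$ and Hardy's inequality near $r=0$. So it suffices to show that $\int_0^\infty|\Psi(t,r)|^2dt\lesssim r$ for $r\ge2$.

\medskip
{\bf Step 1.} We treat $\Psi_1$. Let $\hat\Psi(\tau,r)$ be the Fourier transform in time, and set $J(\tau)=\|\jr^{-3/4}\hat\Psi_r(\tau)\|$. By \eqref{linLED}, $\|J\|_{L^2(\R)}\lesssim1$. Moreover, $|\hat\Psi(\tau,r)|\lesssim\jr^{5/4}J(\tau)$. By \eqref{V2}, for almost every $\tau$ the function $f=\hat\Psi_1(\tau,\cdot)$ satisfies
\[
f''+(E+r^{-2})f=O(r^{-2}J)\quad\text{for }r\ge1,\qquad E=\tau^2-1\ge-1 .
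\]
Put $x=\log r$ and $f=r^{1/2}Y(x)$. Then
\[
Y''+\Omega Y=O(e^{-x/2}J),\qquad \Omega=\tfrac34+Ee^{2x},\qquad |Y|\lesssim e^{3x/4}J .
\]
There is also $x_0\in[0,\log2]$ with $|Y(x_0)|+|Y'(x_0)|\lesssim J$. We claim that $|Y|\lesssim J$ for $x\ge x_0$, uniformly in $E$.

If $E\ge0$, then $\Omega\ge\frac34$ is nondecreasing. The derivative of $(|Y|^2+|Y'|^2/\Omega)^{1/2}$ is therefore at most $Ce^{-x/2}J$, and the claim follows.

If $E<0$, we pass through at most three regions. Where $|E|e^{2x}\le\frac12$, the function $\Omega\in[\frac14,\frac34]$ decreases, and the derivative of $(\Omega|Y|^2+|Y'|^2)^{1/2}$ is at most $Ce^{-x/2}J$. The region $\frac12\le|E|e^{2x}\le2$ has length $\log2$ and $\Omega$ is bounded there, so Gronwall's lemma applies. Where $|E|e^{2x}\ge2$, we have $-\Omega\ge\frac54$. Then $e^x$ is a supersolution that grows faster than $Y$, and the maximum principle gives $|Y|\lesssim J$.

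Thus $|f(r)|^2\lesssim rJ(\tau)^2$, and we conclude by Plancherel's theorem.

\medskip
{\bf Step 2.} We treat $\Psi_2$. The function $y=\chi\Psi_2$ solves $y_{tt}-y_{rr}+\mu^2y=G$ on the half-line, with the Dirichlet condition. By \eqref{V2} and \eqref{linLED}, $\|\jr^2G\|_{L^2_{t,r}}\lesssim1$. For $t\ge0$, split $y=y^0+y^1$, where $y^0$ is a free wave and $y^1$ has zero initial data.

With $\omega=(\mu^2+\xi^2)^{1/2}$, we have
\[
y^0=\operatorname{Re}\int_0^\infty e^{it\omega}\sin(r\xi)\alpha(\xi)\,d\xi,\qquad\|\omega\alpha\|\lesssim1 .
\]
Plancherel's theorem in $t$ and $\sin^2(r\xi)\le r\xi$ give
\[
\int_\R|y^0|^2dt\lesssim\int_0^\infty\sin^2(r\xi)|\alpha|^2\frac\omega\xi\,d\xi\lesssim r .
\]
For $\operatorname{Im}\kappa>0$, the Dirichlet Green function of $-\partial_r^2-\kappa^2$ is $\kappa^{-1}\sin(\kappa\min(r,s))e^{i\kappa\max(r,s)}$. Its modulus is at most $s$. Taking the Fourier--Laplace transform in time, and using the inequalities of Plancherel and Minkowski, we get
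\[
\|y^1(\cdot,r)\|_{L^2(0,\infty)}\le\int s\,\|G(\cdot,s)\|_{L^2_t}\,ds\lesssim1 .\qedhere
\]
\end{proof}

\subsection{Conclusion. Proof of \eqref{scat}}
Let $U$ be as in Theorem \ref{TH1}. By time reversal, we only consider $t\to+\infty$.

\medskip
{\bf Step 1.} We show that $U$ is asymptotic to a solution of the linearized equation. The linearized flow is unitary on $\cE$ for the equivalent norm $(\langle\cL U,U\rangle+\|U_t\|^2)^{1/2}$. By Duhamel's formula, duality and the Cauchy criterion, it suffices to prove that
\begin{equation}\label{cauchycrit}
\sup_\Psi\Big|\int_{T_1}^{T_2}\!\!\int N\cdot\Psi_t\,dt\Big|\to0\qquad\text{as }T_2>T_1\to\infty,
\end{equation}
where $\Psi$ ranges over the solutions in Lemma \ref{le:sharp}. That lemma gives $\|\jr^{-5/4}\Psi_t\|_{L^2_{t,r}}\lesssim1$ on $t>0$. The proof of \eqref{Nflat} does not use regularity. Hence $N^\flat$ contributes $O(\|\sigma\|_{L^2(T_1,\infty)})$.

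We decompose $r^{-1}\chi\,Q(U)\cdot\Psi_t$ with the dyadic partition. For any fixed $K_0\ge8$, the terms with $K<K_0$ together contribute at most $C_{K_0}\|\sigma\|_{L^2(T_1,\infty)}$. We claim that each shell $K\ge8$ contributes $O(K^{-1/4})$, uniformly in $T_1$, $T_2$ and $\Psi$. Since $\sigma\in L^2(\R)$, letting $T_1\to\infty$ and then $K_0\to\infty$ will give \eqref{cauchycrit}.

The contribution of a shell is a linear combination of terms $K^{-1}\iint y_1y_2y_3$, with
\[
y_1=\tilde\zeta(r/K)\partial_t\Psi_i,\qquad y_2=Kr^{-1}\zeta(r/K)f_2,\qquad y_3=\tilde\zeta(r/K)f_3,\qquad f_2,f_3\in\{u,v\}.
\]
The masses are $(\mu,\mu,\mu)$ or a permutation of $(1,1,\mu)$, so Lemma \ref{le:NF} applies. Let
\[
\nu(t)=\|\vec\Psi\|_{H^1(I_K)\times L^2(I_K)},\qquad d(t)=\|\partial_rz_2\|+\|\partial_rz_3\| .
\]
Lemma \ref{le:sharp}, Lemma \ref{le:shell} and Theorem \ref{TH2} give
\begin{equation}\label{norms}
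\|\nu\|_{L^2_t}\lesssim K,\qquad\|n\|_{L^2_t}+\|d\|_{L^2_t}\lesssim K^{3/4},\qquad\|z_2\|_{L^2_{t,r}}\lesssim K^{7/4}.
\end{equation}
From $\Psi_{tt}=\Psi_{rr}-\cV\Psi$ we get $\|z_1\|\lesssim\nu\lesssim1$. The function $\Psi_t$ solves the same equation, so by \eqref{V2}
\[
g_1=\partial_rg^\sharp+g^\flat,\qquad g^\sharp=-2K^{-1}\tilde\zeta'(r/K)\,\partial_t\Psi_i,\qquad\|g^\sharp\|\lesssim K^{-1}\nu,\qquad\|g^\flat\|\lesssim K^{-2}\nu .
\]
By \eqref{B1}, the boundary terms in Lemma \ref{le:NF} are $O(1)$. By \eqref{B1}, \eqref{B2} and Lemma \ref{le:shell},
\begin{align*}
|B(\Lambda_1^{-1}g_1,z_2,z_3)|&\lesssim K^{-1}\nu\,d+K^{-2}\nu\,\|z_2\|,\\
|B(z_1,\Lambda_2^{-1}g_2,z_3)|+|B(z_1,z_2,\Lambda_3^{-1}g_3)|&\lesssim K^{-1}\nu\,n^{1/2}d^{1/2}.
\end{align*}
By \eqref{norms}, the time integrals of these terms are $O(K^{3/4})$. Multiplying by $K^{-1}$ proves the claim.

\medskip
{\bf Step 2.} We show that every finite energy solution $\Psi$ of the linearized equation is asymptotic to a free wave. We have
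\[
\cL^{-1}-\cL_0^{-1}=-\big(r^{-1}\cL^{-1}\big)^*\;r^2\big(\cV-\operatorname{diag}(1,\mu^2)\big)\;\big(r^{-1}\cL_0^{-1}\big).
\]
The middle factor is bounded, by \eqref{V0} and \eqref{V2}. The kernel of $\cL_0^{-1}$ is $O(\min(r,1)e^{-\mu|r-s|})$, so $r^{-1}\cL_0^{-1}$ is Hilbert--Schmidt. So is $r^{-1}\cL^{-1}$, because $\cL_0\cL^{-1}$ is bounded. Hence $\cL^{-1}-\cL_0^{-1}$ is of trace class.

By the Kato--Birman theorem and the invariance principle \cite[Theorem XI.11]{RS}, this implies that the wave operators of the pair $(\sqrt\cL,\sqrt{\cL_0})$ exist and are complete. By Theorem \ref{TH3}, they are unitary. Thus, for $f=\sqrt\cL\Psi(0)+i\Psi_t(0)$, there is $f_+$ with $\|f_+\|=\|f\|$ and
\[
\|e^{-it\sqrt\cL}f-e^{-it\sqrt{\cL_0}}f_+\|\to0 .
\]
By the intertwining property, the same convergence holds for $\cL^{-1/2}f$ and $\cL_0^{-1/2}f_+$. So the free wave $\Psi_+=\operatorname{Re}\big(e^{-it\sqrt{\cL_0}}\cL_0^{-1/2}f_+\big)$ satisfies
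\[
\|\Psi-\Psi_+\|+\|\partial_t(\Psi-\Psi_+)\|\to0 .
\]
If $\Psi$ is regular, then $\Psi$ and $\Psi_+$ are bounded in $H^2$, and interpolation gives convergence in $\cE$. The general case follows by density.

\medskip
Steps 1 and 2 prove \eqref{scat}. The local energy of a free Klein--Gordon wave tends to zero, which gives the last assertion of Theorem \ref{TH1}. \qed

\end{document}
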